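\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cor}{Corollary}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tM}{\tilde M}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spa}{span}

\begin{document}

\title[Nonpositively curved 4-manifolds as graph manifolds]
{Nonpositively curved 4-manifolds with zero Euler characteristic
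as graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed nonpositively curved Riemannian 4-manifold has zero
Euler characteristic if and only if it can be cut along flat totally
geodesic hypersurfaces into pieces whose universal covers split off a
line. It follows that its Euler characteristic vanishes exactly when its
simplicial volume does, as conjectured by Connell, Ruan and Wang. Along
the way we obtain such a decomposition, in every dimension, for all closed
nonpositively curved manifolds with conullity at most three.
\end{abstract}
\maketitle

Let $M^n$, $n\geq4$, be a closed connected smooth Riemannian manifold with
nonpositive sectional curvature and curvature tensor $R$. By an
observation of Milnor, published in \cite{ch}, the function
$$
h=|R|^2-4|\Ric|^2+\Scal^2
$$
is nonnegative. For $n=4$ its integral is $32\pi^2\chi(M)$, and hence
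$\chi(M)\geq0$. This paper describes the case of equality.

Denote by $\Gamma(p)=\{x\in T_pM:R(x,\cdot)=0\}$ the {\it nullity} of $R$
at $p$, and call its codimension the {\it conullity}. We say that $M^n$ is
{\it CN$k$} if its conullity is everywhere at most $k$. Then $h$ vanishes
on CN3 manifolds. Several known results point to a connection between
nullity, the vanishing of topological invariants, and graph manifolds:

\begin{itemize}[leftmargin=0.6cm]
\item Gromov \cite{g1} constructed nonpositively curved metrics on
3-dimensional graph manifolds, and Schroeder \cite{sc1} showed that every
such metric is a local product on each piece. Cao, Cheeger and Rong
\cite{ccr1} found a similar structure in all dimensions when the
nonpositively curved metric is itself sufficiently collapsed. Assuming only
that the manifold carries an F-structure, they obtained local splittings in
\cite{ccr2}, and proved in dimension three that these fit together as in a
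graph manifold;

\item Florit and Ziller \cite{fz} proved, for any sign of the curvature,
that a complete CN2 manifold of finite volume is a local product at its
nonflat points. They obtained a global decomposition along flat
hypersurfaces provided that the nullity foliation extends to a dense and
locally finite open set, and asked what can be said without these two
hypotheses;

\item Connell, Ruan and Wang \cite{crw} showed that if $n=4$ and
$\chi(M)=0$ then the Ricci tensor is degenerate at some point, and that the
set where it is nondegenerate is foliated by flat totally geodesic
hypersurfaces. For real analytic metrics they deduced that the universal
cover splits off a line. They conjectured that, for $n=4$, the simplicial
volume $\|M\|$ vanishes if and only if $\chi(M)$ does. One direction follows
from the inequality $\chi(M)\leq11\|M\|$ of Kim and Wan \cite{kw}, while the
other was known for analytic metrics.
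\end{itemize}

\medskip

Our building blocks are those of \cite{fz}, with 3-manifolds in place of
surfaces. By a {\it twisted cylinder} we mean a compact quotient
$$
(Y^3\times\R^{n-3})/G',
$$
where $Y^3$ is a complete simply connected 3-manifold whose boundary, if
nonempty, is flat and totally geodesic, and $G'$ is a discrete group of
isometries of the product metric which acts freely.

\medskip

{\it Definition.} A closed Riemannian manifold is a {\it geometric 3-graph
manifold} if cutting it along a finite, possibly empty, family of disjoint
closed embedded flat totally geodesic hypersurfaces produces pieces that are
isometric to twisted cylinders.

\medskip

The hypersurfaces may be one-sided. Our main result is the following.

\begin{main}\label{mA}
A closed Riemannian 4-manifold with nonpositive sectional curvature has zero
Euler characteristic if and only if it is a geometric 3-graph manifold.
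\end{main}

The decomposition is isometric for the given metric. We will also see that
each piece is Seifert fibered by closed flat totally geodesic submanifolds.
Combining Theorem~\ref{mA} with \cite{kw} we get:

\begin{cor}\label{c1}
For a closed Riemannian 4-manifold $M$ with nonpositive sectional curvature
the following are equivalent:
\begin{enumerate}[label=\alph*)]
\item $\chi(M)=0$;
\item $\|M\|=0$;
\item the minimal volume of $M$ is zero;
\item $M$ admits an F-structure of positive rank;
\item the Ricci tensor is degenerate at every point;
\item $M$ is a geometric 3-graph manifold.
\end{enumerate}
\end{cor}

The equivalence of $(a)$ and $(b)$ is Conjecture 4 in \cite{crw}. That $(b)$
implies $(e)$ says that negative Ricci curvature at a single point forces
$\|M\|>0$, which is the 4-dimensional case of a conjecture of Connell and
Wang \cite{cw}. That $(d)$ implies $(f)$ extends the semirigidity of
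\cite{sc1,ccr2} to dimension four. Since a closed flat totally geodesic
hypersurface is $\pi_1$-injective, we also obtain a strict form of Milnor's
inequality.

\begin{cor}\label{c2}
A closed nonpositively curved 4-manifold has $\chi>0$, unless its
fundamental group contains $\Z^3$ or its universal cover splits off a line.
\end{cor}

Theorem~\ref{mA} is the case $n=4$ of a result valid in all dimensions.

\begin{main}\label{mB}
Let $M^n$, $n\geq4$, be a closed Riemannian manifold with nonpositive
sectional curvature. Then the following are equivalent:
\begin{enumerate}[label=\alph*)]
\item $\int_M\big(|R|^2-4|\Ric|^2+\Scal^2\big)=0$;
\item $M^n$ is CN3;
\item $M^n$ is a geometric 3-graph manifold.
\end{enumerate}
\end{main}

No regularity of the sets where the nullity jumps is assumed. In particular,
in nonpositive curvature the density and local finiteness hypotheses of
\cite{fz} can be dropped, at the price of allowing 3-dimensional bases. We
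make no claim about the existence of a decomposition with 2-dimensional
bases for CN2 manifolds.

\smallskip

The two nontrivial implications have independent proofs. For
$(a)\Rightarrow(b)$ we apply the divergence theorem on a possibly very
irregular set, using a vector field which is tangent to the nullity wherever
it could leave that set. For $(b)\Rightarrow(c)$ we do not study the
components of the set of nonflat points directly. Instead we take, in the
universal cover, the union of all flats parallel to a given $(n-3)$-flat.
This set is convex, and we show that its boundary can be developed into
Euclidean space. This produces the flat hypersurfaces. Convexity is essential
in the argument, which leaves open:

\begin{question*}
Is every closed CN2 manifold of dimension at least four, with curvature of
arbitrary sign, a geometric 3-graph manifold?
\end{question*}

Section~\ref{examples} contains examples, and Section~\ref{nullity} the facts
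we need about the nullity. In Section~\ref{tensor} we prove the equivalence
of $(a)$ and $(b)$ in Theorem~\ref{mB}. The cutting hypersurfaces are chosen
in Section~\ref{hyper}, and the boundaries of parallel sets are studied in
Section~\ref{boundary}. The proofs of Theorem~\ref{mB} and
Corollary~\ref{c1} are completed in Section~\ref{mainsec}.

\section{Examples}\label{examples}

The following examples illustrate the statements and the difficulties in
proving them.

\medskip

{\bf 1.} {\it Three-dimensional bases are needed.}
Flattening the cusp of the figure eight knot complement gives a compact
nonpositively curved manifold $N^3$, hyperbolic on an open set, which near
its boundary is the product of an interval and a rectangular torus
$S^1(a)\times S^1(b)$. Glue two copies of $N^3\times S^1(a)$ by the isometry
of the boundary that exchanges the two circles of length $a$. The result has
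$\chi=0$, irreducible universal cover, and conullity three on an open set.

\medskip

{\bf 2.} {\it Theorem~\ref{mB} is not local.}
Let $f>0$ be a function on $\R^3$ with positive definite Hessian. The metric
$|dx|^2+f(x)^2dy^2$ on $\R^3\times\R$ is complete and nonpositively curved,
and has $h\equiv0$. Its Ricci tensor is negative definite. By \cite{crw},
metrics of this form, with $f$ also depending on $y$, are what has to be
excluded in a closed 4-manifold.

\medskip

{\bf 3.} {\it Parallel sets with curved boundary.}
Let $f\geq1$ be a smooth convex function on the hyperbolic plane $H^2$,
equal to $1$ exactly on a closed disc $D$. The metric
$dt^2+f^2ds^2+g_{H^2}$ is nonpositively curved and CN3. Over $D$ the nullity
leaves are 2-flats, and the union of the flats parallel to them is
$\R^2\times D$, whose boundary is not totally geodesic. To continue the
product structure past this boundary one has to single out the direction
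$\partial_t$ in the leaves. Finding such a direction is the last step of our
proof.

\section{The nullity in nonpositive curvature}\label{nullity}

From now on $M^n$ is as in Theorem~\ref{mB}, $\tM$ is its universal cover,
and $G$ is the deck group. We set
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$,
$R(x,y,z,w)=\la R(x,y)z,w\ra$, and $S=-\Ric\geq0$, seen as an endomorphism.

A subspace $E\subset T_pM$ is called {\it flat} if all its planes have zero
curvature, or equivalently if the restriction of $R$ to $E$ has zero scalar
curvature. A plane $\spa\{x,y\}$ with zero curvature is a maximum of the
sectional curvature, so $R(x,y)y=0$. Polarization and the first Bianchi
identity then show that $\Gamma=\ker S$, and that $R(x,y)z=0$ for $x,y,z$ in
a flat subspace. Hence, if $E=\nu^\perp$ is a flat hyperplane with unit
normal $\nu$, then
\begin{equation}\label{flathyp}
R(x,y)=0,\quad R(x,\nu)\nu=-Qx,\quad Sx=Qx,\quad S\nu=(\tr Q)\nu,
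\end{equation}
for $x,y\in E$, where $Q\geq0$ is a self-adjoint endomorphism of $E$. In
particular $\Gamma\subset E$, unless $R=0$ at $p$.

On an open set where the conullity is constant, $\Gamma$ is a totally
geodesic distribution. Its splitting tensor is
$C_TX=-(\nabla_XT)_{\Gamma^\perp}$ for $T\in\Gamma$, and it vanishes for
$X\in\Gamma$. The second Bianchi identity gives
\begin{equation}\label{bianchi}
(\nabla_TR)(X,Y)=R(C_TX,Y)+R(X,C_TY).
\end{equation}
Along a {\it nullity geodesic}, that is, a geodesic $\gamma$ in a leaf,
$C=C_{\gamma'}$ satisfies $C'=C^2$; see \cite[Section 3]{fz}. So, in a
parallel frame, the solutions of $J'=-CJ$ are $J(t)=(I-tC(0))J(0)$. By
\eqref{bianchi}, $R(J_1,J_2)$ is parallel for any two of them. Since these
fields extend to an endpoint of $\gamma$, and the conullity is lower
semicontinuous,
\begin{equation}\label{endpoint}
\text{\it the conullity does not change at an endpoint of a nullity geodesic.}
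\end{equation}
Thus the leaves are complete where the conullity is maximal.

A {\it $k$-flat} is a totally geodesic copy of $\R^k$ in $\tM$, and two
flats are {\it parallel} if their Hausdorff distance is finite. The {\it
parallel set} $P(F)$ of a $k$-flat $F$ is the union of all flats parallel to
$F$. It is closed and convex, and splits isometrically as $\R^k\times Y$; we
refer to \cite{bh} for this and other standard facts on convexity. We call
the flats $\R^k\times\{y\}$ and their tangent vectors {\it vertical}. A
closed convex subset of $P(F)$ that contains one vertical flat is a union of
vertical flats. If the interior $P(F)^\circ$ is nonempty, then the vertical
vectors lie in $\Gamma$ at all points of $P(F)$.

For the set of maximal conullity the next result is known, see \cite{gu,gz},
and for conullity two it follows from the proof of Theorem 3.1 in \cite{fz}.
We need it on other open sets as well, so we give a proof, based as theirs
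on recurrence.

\begin{prop}\label{parallel}
Let $V\subset M$ be an open set on which the conullity is constant and the
leaves of $\Gamma$ are complete. Then $\Gamma$ is parallel on $V$, and each
lift $F\subset\tM$ of a leaf is contained in $P(F)^\circ$.
\end{prop}
\begin{proof}
The geodesic flow on the unit sphere bundle of $\Gamma|_V$ has Jacobian
$\det(I-tC_T)$. This is a positive polynomial in $t$ whose integral over the
bundle is finite and independent of $t$. By Fatou's lemma it is constant.
So each $C_T$ is nilpotent and the flow preserves the volume. By Poincar\'e
recurrence and continuity, a tensor which is polynomial along every nullity
geodesic, in a parallel frame, is parallel along the leaves.

Since $(I-tC_T)^{-1}$ is a polynomial, this applies to $R$, and hence both
sides of \eqref{bianchi} vanish. Next, let $A$ be any tensor parallel along
the leaves. Then $\nabla^2_{T,X}A=\nabla^2_{X,T}A=\nabla_{C_TX}A$, so
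$\nabla_JA$ is parallel along $\gamma$ whenever $J'=-CJ$. Thus $\nabla A$ is
polynomial along $\gamma$. We conclude that $\nabla A$ is parallel along the
leaves too, and that $\nabla_{C_TX}A=0$.

Let $\Pi$ be the orthogonal projection onto $\Gamma$, and let $Z=C_TX$ for
local vector fields $T\in\Gamma$ and $X$. By the above,
$$
\nabla_Z\Pi=0,\qquad \nabla_Z(\nabla\Pi)=0,\qquad\nabla_Z(\nabla^2\Pi)=0.
$$
Moreover $\nabla^2\Pi$ is symmetric, since the curvature operators commute
with $\Pi$. Set
$K=\{Y:\nabla_Y\Pi=0\}$, the common kernel of the splitting tensors. If $Z'$
is a field in $K$ with $\nabla_{Z'}(\nabla\Pi)=0$, then differentiating
$\nabla_{Z'}\Pi=0$ gives $\nabla_YZ'\in K$ for all $Y$. This applies to
$Z'=Z$, and also to $Z'=\nabla_ZZ$, as one sees by differentiating the second
equation along $Z$. In the same way, $\nabla_ZY\in K$ for every field
$Y\in K$. Therefore
$$
R(Z,Y)Z=\nabla_Z\nabla_YZ-\nabla_Y\nabla_ZZ-\nabla_{[Z,Y]}Z\in K
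$$
for all $Y$. On the other hand, $R(Z,Y)=-R(X,C_TY)=0$ for $Y\in K$. So the
self-adjoint operator $R(\cdot,Z)Z$ has square zero, and hence vanishes. Then
$Z\in\ker S=\Gamma$, and since $Z\in\Gamma^\perp$ we get $C=0$.

Finally, if $T(s)\in\Gamma$ is parallel along a curve in the lift of $V$,
the Jacobi fields of the variation $\exp(tT(s))$ are parallel. So nearby
leaves are parallel flats.
\end{proof}

\section{The structure of the curvature tensor}\label{tensor}

Here we prove the first part of Theorem~\ref{mB}.

\begin{theorem}\label{cn3}
We have $h\geq0$, and $h\equiv0$ if and only if $M^n$ is CN3.
\end{theorem}

We start with the pointwise statement, which for $n=4$ is contained in
\cite{ch,crw}.

\begin{lem}\label{point}
At every point $h\geq0$, with equality if the conullity is at most three. If
$h(p)=0$, then either the conullity at $p$ is at most three or $T_pM$
contains a flat hyperplane.
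\end{lem}
\begin{proof}
The number $h/8$ is the sum of the Pfaffians $\Pf$ of the restrictions of $R$
to the coordinate 4-spaces of an orthonormal basis. Such a Pfaffian vanishes
if the 4-space meets $\Gamma$ nontrivially. By \cite{ch}, see also
\cite[Section 2.1]{crw}, given a plane of minimal curvature in a 4-space
there is an orthonormal basis whose first two vectors span this plane and in
which
$$
\Pf=K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}+R_{1234}^2+R_{1342}^2+R_{1423}^2,
$$
where the $K_{ij}$ are sectional curvatures. So $h\geq0$, and $h(p)=0$ means
that $\Pf=0$ on every 4-space. In that case one factor of each of the three
products vanishes. The three corresponding pairs $ij$ either have a common
index or omit a common index. Hence the restriction of $R$ to any 4-space has
either nontrivial nullity or a flat hyperplane.

Assume that $h(p)=0$ and $R\neq0$ at $p$. Let $A=\spa\{e_1,e_2\}$ be a plane
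of minimal curvature in $T_pM$. The formula for $\Pf$ shows that $A^\perp$ is
flat and that $R(e_1,e_2,x,y)=0$ for $x,y\in A^\perp$. Since $A$ is a
critical plane, $R(e_1,e_2)$ is then a nonzero multiple of $e_1\wedge e_2$.
So $\Gamma\subset A^\perp$, and $x\in A^\perp$ lies in $\Gamma$ if and only
if the semidefinite form $q_x(a)=R(x,a,a,x)$ vanishes on $A$.

Suppose that the conullity is at least four, and take $x,y\in A^\perp$
independent modulo $\Gamma$. The restriction of $R$ to $A+\spa\{x,y\}$ has no
nullity, so it has a flat hyperplane. By \eqref{flathyp} and the form of
$R(e_1,e_2)$, the normal of this hyperplane lies in $A$. Hence $q_x$ and
$q_y$ vanish on the same line of $A$. As $q_x\neq0$ vanishes on at most one
line, this line $\R a$ is the same for all
$x\in A^\perp\setminus\Gamma$, and $A^\perp+\R a$ is flat.
\end{proof}

Assume now that $h\equiv0$. We have to show that the open set $U$ where the
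conullity is at least four is empty.

Let $\Omega$ be the open set where $S$ has rank at least three and its
largest eigenvalue is simple. On $\Omega$ let $\nu$ be a unit eigenvector for
this eigenvalue, which is smooth up to sign, and put
$$
E=\nu^\perp,\qquad Q=S|_E,\qquad B=\nabla\nu,\qquad \xi=-\nabla_\nu\nu,
\qquad r=|\xi|^2.
$$
Consider the relatively closed set
$$
Z=\{p\in\Omega: E\text{ is flat and }B|_E=0\text{ at }p\}.
$$
Let $\sigma_k$ be the elementary symmetric functions of the eigenvalues of
$Q$, and let $N=\sigma_2I-\sigma_1Q+Q^2$ be its second Newton tensor; cf.\
\cite{re}. On an eigenvector of $Q$, the eigenvalue of $N$ is the second
symmetric function of the remaining eigenvalues. Hence
\begin{equation}\label{newton}
0\leq N\leq\sigma_2I,\qquad 0\leq QN\leq\sigma_3I,\qquad \tr QN=3\sigma_3.
\end{equation}
For $0<\e\leq1$ we define a smooth vector field on $\Omega$ by
$$
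\Theta=\frac{N\xi}{r+\e}.
$$

\begin{lem}\label{invariant}
The set $Z$ contains $U$ and is invariant under the local flow of $\Theta$.
\end{lem}
\begin{proof}
By Lemma~\ref{point} and \eqref{flathyp} we have $U\subset\Omega$, and on
$U$ the hyperplane $E$ is flat and $Q$ has rank at least three. For
$x,y\in E$, the second Bianchi identity for $(x,y,\nu)$, evaluated on
$\Lambda^2E$, reads
$$
Bx\wedge Qy=By\wedge Qx.
$$
Suppose that $Qx,Qy,Qz$ are independent. Wedging with $Qx$ shows that $Bx$
lies in $\spa\{Qx,Qy\}$, and likewise in $\spa\{Qx,Qz\}$. So
$Bx=\lambda_xQx$, and similarly for $y$ and $z$. The identity now gives
$\lambda_x=-\lambda_y=\lambda_z=-\lambda_x$. Such vectors $x$ are dense in
$E$, and thus $U\subset Z$.

If $Z$ is not invariant, there is an integral curve $c\colon[0,b)\to\Omega$
of $\pm\Theta$ with $c(0)\in Z$ and $c(t)\notin Z$ for $t>0$. On the open
set $\Omega\setminus Z$ the conullity is three and $Q$ has rank two, so the
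image of $N$ is $\ker Q=\Gamma$. Hence $c$ is tangent to a nullity leaf for
$t>0$. The conullity at $c(0)$ is also three. So the eigenspaces of the
$n-3$ smallest eigenvalues of $S$ extend $\Gamma$ smoothly to a neighborhood
of $c$, and $C_{c'}$ is continuous on $[0,b)$.

Where the conullity is three, identify $\Lambda^2\Gamma^\perp$ with
$\Gamma^\perp$, so that $R$ becomes a self-adjoint endomorphism $A\leq0$ of
$\Gamma^\perp$. We have $A\nu=\kappa\nu$, where $\kappa$ is the curvature of
the plane $E'=E\cap\Gamma^\perp$. This is the largest eigenvalue of $A$, it
is simple, and it vanishes if and only if $E$ is flat. On
$\Omega\setminus Z$, equation \eqref{bianchi} and its transpose become
$$
\nabla_TA=A(\tr C_T-C_T^{\,t})=(\tr C_T-C_T)A,\qquad T\in\Gamma.
$$
So $A$ has constant rank along $c$, and therefore $\kappa\circ c=0$.
Moreover $C_TA=AC_T^{\,t}$, so along $c$ the tensor $C_T$ preserves the image
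$E'$ of $A$, and hence preserves $E$.

Let $T\in\Gamma$ be a local vector field on $\Omega\setminus Z$. Then
$\nabla_T\nu\in E'$, and differentiating $A\nu=\kappa\nu$ gives
$$
(A-\kappa)\nabla_T\nu=\kappa\,(C_T\nu)_{E'}.
$$
Thus $\nabla_T\nu$ is $\kappa$ times a smooth field. Since $\kappa\leq0$
attains its maximum along $c$, the field $\nabla_T\nu$ and its first
derivatives vanish there. It follows that $E$ is parallel along $c$, and that
along $c$
$$
(\nabla_TB)X=\nabla^2_{X,T}\nu=\nabla_X\nabla_T\nu-B(\nabla_XT)=B(C_TX).
$$
So $B|_E$ solves a linear differential equation along $c$ with continuous
coefficients, and vanishes at $c(0)$. Hence $c$ is contained in $Z$, a
contradiction.
\end{proof}

\begin{lem}\label{div}
Almost everywhere on $Z$ we have
$$
(r+\e)^2\dv\Theta=3(r+\e)\sigma_3-2\la QN\xi,\xi\ra-2\e\la N\xi,\xi\ra.
$$
\end{lem}
\begin{proof}
We compute at a Lebesgue density point of $Z$. There, every smooth tensor
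vanishing on $Z$ vanishes to infinite order. So we may differentiate the
identities \eqref{flathyp} and $B|_E=0$. For fields $x,y\in E$ we have
$\la\nabla_\nu x,\nu\ra=\la x,\xi\ra$. The equation $R(x,\nu)\nu=-Qx$ and the
second Bianchi identity for $(x,y,\nu)$, applied to $\nu$, then give
$$
\nabla_x\xi=Qx-\la x,\xi\ra\xi,\qquad
(\nabla_xQ)y+\la x,\xi\ra Qy=(\nabla_yQ)x+\la y,\xi\ra Qx.
$$
In an orthonormal basis of $E$,
$N^i_j=\frac12\delta^{iab}_{jcd}Q_a^cQ_b^d$, where $\delta$ is the
generalized Kronecker symbol. By its skew-symmetry and the second equation,
$$
\nabla_iN^i_j=\delta^{iab}_{jcd}(\nabla_iQ_a^c)Q_b^d
=-\delta^{iab}_{jcd}\,\xi_iQ_a^cQ_b^d=-2N^i_j\xi_i.
$$
The direction $\nu$ contributes $\la\nabla_\nu(N\xi),\nu\ra=\la N\xi,\xi\ra$
to the divergence of $N\xi$. Hence
$$
\dv(N\xi)=-2\la N\xi,\xi\ra+\big(3\sigma_3-\la N\xi,\xi\ra\big)
+\la N\xi,\xi\ra=3\sigma_3-2\la N\xi,\xi\ra.
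$$
Together with $dr(N\xi)=2\la QN\xi,\xi\ra-2r\la N\xi,\xi\ra$, this proves the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cn3}]
The second symmetric function of the $n-1$ smallest eigenvalues of $S$
extends $\sigma_2$ to a Lipschitz function on $M$. It is positive on $Z$. For
$\delta>0$ the set $Z\cap\{\sigma_2\geq\delta\}$ is compact: a limit point
has a flat hyperplane and $\sigma_2>0$, so it lies in $\Omega$ by
\eqref{flathyp}.

Fix a smooth function $\phi$ with $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on
$[2,\infty)$, and let $\phi_\delta=\phi(\sigma_2/\delta)$. By
Lemma~\ref{invariant} and compactness, the flow of $\phi_\delta\Theta$ is
defined on $Z$ for all times and maps $Z$ onto itself. Differentiating the
volume of the image of $Z$ gives
$$
\int_Z\phi_\delta\dv\Theta=-\int_Zd\phi_\delta(\Theta).
$$
By \eqref{newton}, $|\Theta|\leq\sigma_2/(2\sqrt\e)$. So the integrand on the
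right is bounded independently of $\delta$. It is supported in
$\{\delta\leq\sigma_2\leq2\delta\}$, whose volume tends to zero with
$\delta$. For fixed $\e$, Lemma~\ref{div} shows that $\dv\Theta$ is
essentially bounded on $Z$. Therefore $\int_Z\dv\Theta=0$, and
Lemma~\ref{div} and \eqref{newton} yield
$$
\int_Z\frac{\sigma_3}{r+1}\leq\int_Z\frac{\sigma_3}{r+\e}
\leq2\int_Z\sigma_2\frac{\e\, r}{(r+\e)^2}.
$$
The last integrand is at most $\sigma_2/4$ and tends to zero pointwise as
$\e\to0$. So $\sigma_3=0$ almost everywhere on $Z$. Since $\sigma_3>0$ on the
open set $U\subset Z$, this set is empty. The other assertions are in
Lemma~\ref{point}.
\end{proof}

\section{Cutting along hyperflats}\label{hyper}

We call an $(n-1)$-flat in $\tM$ a {\it hyperflat}. A locally finite family
of disjoint hyperflats cuts $\tM$ into closed convex sets, its {\it
chambers}. The next result makes no assumption on the nullity. It is
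essentially due to Schroeder \cite{sc2} and Leeb and Scott \cite{ls}; we
include a proof since we have to control hyperflats that are not periodic.

\begin{prop}\label{cut}
There is a $G$-invariant locally finite family of disjoint hyperflats such
that each chamber $W$ either splits off $\R^{n-2}$ isometrically, or has the
property that no hyperflat meets $W^\circ$.
\end{prop}

The following form of recurrence will be used here and in
Section~\ref{mainsec}.

\begin{lem}\label{rec}
Let $L$ be an $(n-2)$-flat through a nonflat point of $P(L)^\circ$, let
$\delta>0$, and let $z_j$ be a sequence at bounded distance from $L$. After
passing to a subsequence, there are $g_j\in G$ such that $g_jz_j$ is bounded
and $g_jL$ is parallel to $L$, at distance less than $\delta$.
\end{lem}
\begin{proof}
We can assume that $z_j\in L$, and that $\delta$ is so small that the
$\delta$-neighborhood of $L$ consists of nonflat points of $P(L)$. There
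$\Gamma$ is the vertical space. As $M$ is compact, along a subsequence there
are $g_j\in G$ with $d(g_jz_j,z_1)<\delta$. The flat $g_jL$ is tangent to
$\Gamma$ at $g_jz_j$, and hence is vertical.
\end{proof}

If $\tM$ splits off $\R^{n-2}$, Proposition~\ref{cut} holds with the empty
family. We assume in the rest of this section that it does not. Then there
is $r_0$ such that
\begin{equation}\label{inradius}
\text{\it no parallel set of an $(n-2)$-flat contains a ball of radius $r_0$.}
\end{equation}
Indeed, otherwise we could translate the centers of larger and larger balls
to a compact set, and obtain in the limit a flat $L$ with $P(L)=\tM$.

Two hyperflats, or two lines (complete geodesics) in a surface, {\it cross}
if they are distinct and intersect. A {\it wall} is a hyperflat crossed by no
other. Crossing is an open condition, so limits of walls are walls. A
hyperflat parallel to a wall is a wall, since the two bound a flat slab.

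\begin{lem}\label{seifert}
Let $L$ be an $(n-2)$-flat such that $P(L)=\R^{n-2}\times D$, where $D$
contains two nonparallel lines. Then $\partial D\neq\emptyset$, and
$\Iso(D)$ is discrete and acts cocompactly. Each boundary curve $\sigma$ of
$D$ is at bounded distance from a periodic line $c_\sigma$, and
$\R^{n-2}\times c_\sigma$ is a wall. A line of $D$ which is not parallel to
any $c_\sigma$ is crossed by another line.
\end{lem}
\begin{proof}
The convex set $D$ is a contractible surface. By \eqref{inradius} all its
points are within distance $r_0$ of $\partial D$. It is not flat, since a
flat convex surface with two nonparallel lines is $\R^2$.

Suppose that the identity component $H$ of the Lie group $\Iso(D)$ is
nontrivial. It preserves each boundary curve and acts faithfully on it. So
$H$ is one-dimensional and transitive on each boundary curve. Then $D/H$ is
an interval, and $\partial D$ is mapped to its endpoints, so it is compact.
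Thus $D$ is compact or quasi-isometric to $\R$, and any two lines in it are
parallel. This contradiction shows that $\Iso(D)$ is discrete.

We may take $L$ through a nonflat interior point. The elements $g_j$ given by
Lemma~\ref{rec} preserve $P(L)$ and induce only finitely many isometries of
$D$. It follows that the elements of $G$ which preserve $P(L)$ and act
trivially on $D$ act cocompactly on $L$. By Bieberbach's theorem they include
a lattice $A$ of translations, and $P(L)$ is the minimal set of $A$. If
$x_j\in P(L)$ and $g_jx_j$ is bounded, then for each generator $a$ of $A$ the
elements $g_jag_j^{-1}$ take finitely many values. So, along a subsequence,
$g_1^{-1}g_j$ centralizes $A$. Hence the centralizer of $A$ acts cocompactly
on $P(L)$, and $\Iso(D)$ acts cocompactly on $D$.

Thus $D$ is the universal cover of a compact 2-orbifold with boundary, and
its group is virtually free and not virtually cyclic. The ideal boundary of
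$D$ is a cyclically ordered Cantor set, any two points of which are joined by
a line. Its gaps correspond to the boundary curves $\sigma$, which are
periodic and hence at bounded distance from periodic lines $c_\sigma$. A line
not parallel to any $c_\sigma$ has further ideal points on both of its sides,
and so is crossed. No line crosses $c_\sigma$ or a line parallel to it. For
otherwise the distance to the crossed line would be a bounded, nonzero,
convex function on a ray, vanishing at its origin.

Finally, let a hyperflat $H'$ cross $\R^{n-2}\times c_\sigma$. Then $H'$
meets $P(L)^\circ$, where the vertical component of its unit normal is a
constant vector $v\in\R^{n-2}$. If $v=0$, then $H'=\R^{n-2}\times c$ for a
line $c$ crossing $c_\sigma$, which is impossible. If $v\neq0$, write
$P(L)^\circ=\R v\times P'$. The closed subset $H'\cap P(L)^\circ$ is locally
a graph over $P'$ with constant slope, so paths in $P'$ lift to it and it
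projects onto $P'$. At its points the nullity vector $v$ is transversal to a
flat hyperplane, so $R=0$ there by \eqref{flathyp}. Then $P(L)$ is flat, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cut}]
We first claim that the distance between nonparallel walls is bounded away
from zero. If not, take nonparallel walls $H_j,H_j'$ and points $p_j\in H_j$
with $d(p_j,H_j')\to0$. After translating, we may assume that $p_j$
converges. Then, along a subsequence, $H_j$ and $H'_j$ converge to the same
hyperflat, since they do not cross. So the largest ball in $H_j$ centered at
$p_j$ on which $d(\cdot,H_j')\leq3r_0$ has finite radius tending to infinity.
Choose a point on its boundary where equality holds, translate it to a
compact set, and pass to a limit. We get walls $H,H'$ such that
$d(\cdot,H')\leq3r_0$ on a half-space of $H$, with equality at some point.
By \eqref{inradius} they are not parallel.

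The boundary $L$ of this half-space is parallel to a flat in $H'$. So $H$ and
$H'$ lie in $P(L)=\R^{n-2}\times D$, and correspond to nonparallel lines of
$D$ which contain asymptotic rays and are crossed by no line. By
Lemma~\ref{seifert} both are parallel to periodic lines. But periodic lines
of a discrete group which contain asymptotic rays are parallel. This proves
the claim.

The parallel set of a wall $H$ is a slab $H\times I$, where $I$ is a point or
a compact interval by \eqref{inradius}. By the claim, the hyperflats that
bound these slabs form a $G$-invariant, locally finite and disjoint family.
Let $W$ be one of its chambers. If $W$ is a slab, we are done. Otherwise
$W^\circ$ meets no wall. Suppose that it meets a hyperflat $H$. Then $H$ is
crossed by a hyperflat $H'$, and $H\subset W^\circ$ since $H$ crosses no
wall. Apply Lemma~\ref{seifert} to $L=H\cap H'$. The two crossing lines of
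$D$ are neither parallel to $c_\sigma$ nor cross it, so they lie on the side
of $c_\sigma$ away from $\sigma$. Thus the walls $\R^{n-2}\times c_\sigma$
separate $L$ from $\partial P(L)$. We conclude that $L\subset W\subset P(L)$,
and $W$ splits off $\R^{n-2}$.
\end{proof}

\section{The boundary of a parallel set}\label{boundary}

In this section $M^n$ is CN3, and $V_3\subset\tM$ denotes the open set where
the conullity is three. By \eqref{endpoint} and Proposition~\ref{parallel},
the nullity leaves in $V_3$ are $(n-3)$-flats, each of which lies in the
interior of its parallel set. Our aim is to show the following.

\begin{prop}\label{ruled}
Let $F$ be an $(n-3)$-flat such that $P=P(F)=\R^{n-3}\times Y$ has nonempty
interior and is not flat. Then for each component of $\partial P$ there is an
$(n-2)$-flat $L$ such that $P(L)$ contains this component and is contained in
$P$.
\end{prop}

As the boundary of a convex set with interior, $\partial P$ is a Lipschitz
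hypersurface, and so it has a tangent hyperplane almost everywhere.

\begin{lem}\label{tangent}
If $q\in\partial P$ is a nonflat point at which $\partial P$ has a tangent
hyperplane, then the conullity at $q$ is two and
$\Gamma(q)\subset T_q\partial P$.
\end{lem}
\begin{proof}
If $q\in V_3$, its nullity leaf is vertical, and then $q\in P^\circ$. So the
conullity at $q$ is two. The eigenvalues of $S$ are constant along the
vertical flat $F_q$ through $q$, and uniformly continuous on $\tM$. Hence, on
some $\delta$-neighborhood $\mathcal N$ of $F_q$, the two largest ones are
separated from the others. The eigenspaces of the $n-2$ smallest ones form a
smooth distribution $\cD\supset\Gamma$ on $\mathcal N$.

Let $V_2$ be the interior of the set where the conullity is two. Then
$V_2\cup V_3$ is dense in $\mathcal N$. On $V_2$ we have $\cD=\Gamma$. On
$V_3$ the metric is locally a product $\R^{n-3}\times Y'$, and $\cD$ is the
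sum of $\R^{n-3}$ and a line field on $Y'$. By continuity, $\cD$ is
integrable on $\mathcal N$, and its leaves are intrinsically flat.

Let $x\in P^\circ$ with $d(x,F_q)<\delta/2$. The leaf of $\cD$ through $x$
contains the vertical flat $F_x$ as a totally geodesic hypersurface. For
$|s|<\delta/2$, let $\psi(x,s)$ be the point at time $s$ on a unit speed
geodesic of this leaf that starts at $x$ orthogonally to $F_x$. Then $\psi$
restricts to a local isometry from the Euclidean slab
$F_x\times(-\delta/2,\delta/2)$ to the leaf. As a map of both variables
$\psi$ is a submersion, since the image of $d\psi$ contains $\cD$ and it
induces the holonomy of the foliation on $T\tM/\cD$.

We claim that each $\psi(F_x\times\{s\})$ is totally geodesic in $\tM$. It is
totally geodesic in its leaf, so we need to see that the second fundamental
form of the leaf vanishes on its tangent space at $z=\psi(x,s)$. As $\psi$ is
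open, it suffices to do this for $z\in V_2\cup V_3$. For $z\in V_2$ the leaf
itself is totally geodesic near $z$. For $z\in V_3$ we show that the tangent
space in question is $\Gamma(z)$. Otherwise, some nullity geodesic through
$z$ corresponds to a straight line in the slab which is not parallel to
$F_x$, and so it meets $F_x$ transversally in the leaf. The intersection point
lies in $V_3\cap P$, where the nullity is vertical. This is a contradiction,
and the claim follows.

So each $\psi(F_x\times\{s\})$ is a flat parallel to $F$, and the image of
$\psi$ is an open subset of $P$. Now suppose that $\cD(q)=\Gamma(q)$ is not
tangent to $\partial P$. Then a geodesic of the leaf through $q$, orthogonal
to $F_q$, enters $P^\circ$. It stays orthogonal to the vertical flats, since
these are parallel. Hence $q$ is in the image of $\psi$, contradicting
$q\in\partial P$.
\end{proof}

Identify $Y$ with $\{0\}\times Y\subset\tM$. For $y\in Y$, the set
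$\exp_y^{-1}(Y)$ lies in the 3-space orthogonal to the vertical, which we
denote by $T_yY$. These spaces are parallel along curves in $Y$. The boundary
$\partial Y$ is a Lipschitz surface, and by Lemma~\ref{tangent}
\begin{equation}\label{free}
R(u,v)=0\quad\text{for }u,v\in T_y\partial Y,\text{ at almost every }
y\in\partial Y.
\end{equation}
Closed smooth convex hypersurfaces with this property bound flat regions, by
a theorem of Ghomi \cite{gh}. His proof, which follows a suggestion of
Petrunin, realizes the hypersurface in Euclidean space and then applies
Kirszbraun's theorem. We use the same strategy for $\partial Y$, which need
not be compact or smooth.

\begin{lem}\label{develop}
Let $\tilde\Sigma$ be the universal cover of a component $\Sigma$ of
$\partial Y$. There is a complete locally convex topological immersion
$f\colon\tilde\Sigma\to\R^3$ that maps each Lipschitz curve to its Cartan
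development. Locally uniformly, for $z$ close to $y$,
\begin{equation}\label{cubic}
f(z)-f(y)=\tau_y(\exp_y^{-1}z)+O(d(y,z)^3),
\end{equation}
where $\tau_y\colon T_yY\to\R^3$ is a linear isometry.
\end{lem}
\begin{proof}
Consider the affine (Cartan) connection of $\tM$, whose parallel transport is
by Euclidean motions. Its curvature is $R$, as the torsion vanishes. By
\eqref{free} and the area formula, the pullback of $R$ by any Lipschitz
homotopy in $\Sigma$ vanishes almost everywhere. The formula that expresses
holonomy as an integral of the curvature holds for Lipschitz homotopies, by
smooth approximation in $\tM$. So this connection has trivial holonomy along
Lipschitz loops that are contractible in $\Sigma$. This defines $f$, and also
isometries $\tau_y$ that are parallel along curves. The map $f$ preserves
lengths, and the length metric of $\tilde\Sigma$ is complete.

Nearby points $y,z$ are joined in $\Sigma$ by a curve of length $O(d(y,z))$.
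In normal coordinates at $y$, parallel transport along this curve differs
from the identity by $O(d(y,z)^2)$. This gives \eqref{cubic}.

Fix $y_0\in\Sigma$, and take normal coordinates on $T_{y_0}Y$ whose third
axis points to an interior point of $Y$. By convexity, $Y$ contains a
truncated cone of fixed size around this direction at every point near $y_0$.
So $\Sigma$ is locally a Lipschitz graph. Near $y_0$ the map $f$ differs from
these coordinates by a map with arbitrarily small Lipschitz constant.
Therefore $f$ maps a neighborhood of $y_0$ in a bi-Lipschitz way onto the
graph of a Lipschitz function $\varphi$ on a planar disc.

For each $y$ near $y_0$, the set $\exp_y^{-1}(Y)$ lies in a half-space
bounded by a plane through the origin, and this half-space contains the above
cone. By \eqref{cubic}, at each point $w_0$ of the disc there is thus an
affine function $\ell$ with $\ell(w_0)=\varphi(w_0)$ and
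$\varphi(w)\geq\ell(w)-O(|w-w_0|^3)$. Hence, for $\e>0$, the sum of
$\varphi+\e|w|^2$ and an affine function has no interior maximum on any
segment. So $\varphi+\e|w|^2$ is convex, and then so is $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ruled}]
By the theorems of van Heijenoort \cite{vh} and Jonker and Norman \cite{jn},
a complete locally convex topological immersion of a connected surface into
$\R^3$ is either a homeomorphism onto the boundary of a convex body, or the
product of a line and a plane curve. A convex body containing a line is
itself such a product.

Suppose first that $f$ is a product. Its rulings are geodesics of $Y$, since
their developments are straight, and they are at bounded distance from each
other. If $\lambda$ is one of them, then $L=\R^{n-3}\times\lambda$ satisfies
$\R^{n-3}\times\Sigma\subset P(L)\subset P$, as desired.

In the remaining case, $f$ identifies $\tilde\Sigma$ with the boundary of a
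closed convex body $K\subset\R^3$ that contains no line. We will show that
$Y$ is then flat, contrary to our assumption.

We claim that the projection $\iota\colon\partial K\to\Sigma\subset Y$
preserves the distances of $\R^3$ and $Y$. Let $y,z\in\partial K$. If the
segment joining them lies in $\partial K$, it is mapped to a geodesic of the
same length. Otherwise it passes through the interior of $K$, and its line
contains no ray of $K$. As the recession cone of $K$ contains no line, some
plane through $y$ and $z$ then cuts $K$ in a compact set. The fibers of
$\iota$ are discrete, so by continuity we can assume that
$\iota(y)\neq\iota(z)$.

Inscribe in this plane section a convex polygon with vertices
$y=y_0,\dots,y_{k-1}$, one of which is $z$, with sides of length at most
$\eta$, and with $\iota(y_i)\neq\iota(y)$ for $i\neq0$. Let $\alpha_i$ be its
interior angles, and $\alpha_i'$ those of the geodesic polygon with vertices
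$\iota(y_i)$. By \eqref{cubic}, corresponding sides have length ratio
$1+O(\eta^2)$, and $\sum|\alpha_i-\alpha_i'|=O(\eta)$. Lay out in the plane,
one next to the other, the comparison triangles of
$\iota(y_0),\iota(y_i),\iota(y_{i+1})$, and let $\beta_i$ be the sum of their
angles at the $i$-th vertex. Then $\beta_i\geq\alpha_i'$ by angle comparison,
while $\sum\beta_i=(k-2)\pi=\sum\alpha_i$. Thus
$\sum|\beta_i-\alpha_i|=O(\eta)$. So the boundary of this fan of triangles is
congruent to the inscribed polygon up to an error $O(\eta)$. Its diagonal from
the vertex of $y$ to the vertex of $z$ has length $d(\iota(y),\iota(z))$.
Letting $\eta\to0$ proves the claim.

A 1-Lipschitz map from a subset of Euclidean space to a complete CAT(0) space
has a 1-Lipschitz extension to the whole space, by \cite{las}. Let
$\Phi\colon K\to Y$ be such an extension of $\iota$. Denote by $O$ the set of
unit vectors $u$ such that neither $u$ nor $-u$ is in the recession cone of
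$K$. It is open, symmetric and nonempty. Fix $x\in K^\circ$. For $u\in O$, the
chord of $K$ through $x$ in direction $u$ is compact, and by the claim $\Phi$
maps it isometrically onto a geodesic, say $\Phi(x+tu)=\exp_{\Phi(x)}(tAu)$.
As $\Phi$ is 1-Lipschitz, $|Au\pm Au'|\leq|u\pm u'|$. So $A$ preserves inner
products and extends to a linear isometry.

Since the exponential map does not decrease distances, $\Phi$ is a smooth
isometric embedding on the open set $K^\circ\cap(x+\R_{>0}O)$. As $x$ varies
these sets cover $K^\circ$. Hence $\Phi\colon K^\circ\to Y\setminus\partial Y$
is a local isometry. Paths of finite length lift under it, because
$\Phi(\partial K)\subset\partial Y$. So it is onto, and $Y$ is flat.
\end{proof}

\section{CN3 manifolds as graph manifolds}\label{mainsec}

The family of hyperflats in Proposition~\ref{cut} projects to finitely many
disjoint closed embedded flat totally geodesic hypersurfaces of $M$. Since a
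geometric 3-graph manifold is clearly CN3, Theorems~\ref{mA} and~\ref{mB}
follow from Theorem~\ref{cn3} and the next result.

\begin{theorem}\label{split}
Let $M^n$ be CN3, and let $W$ be a chamber as in Proposition~\ref{cut} such
that no hyperflat meets $W^\circ$. Then $W$ splits off $\R^{n-3}$
isometrically.
\end{theorem}

We fix such a chamber $W$. We will repeatedly use that if
$P(L)=\R^{n-2}\times D$, then each line of $D$ gives a hyperflat.

\begin{lem}\label{alt}
Let $F$ be an $(n-3)$-flat such that $P=P(F)$ is not flat and $P^\circ$ meets
$W^\circ$. Then either $W\subset P$, or $P\cap W\subset P(L)$ for some
$(n-2)$-flat $L$.
\end{lem}
\begin{proof}
If $W\not\subset P$, there is a point $q\in\partial P\cap W^\circ$. Let
$\Sigma$ be the component of $\partial P$ through $q$. By
Proposition~\ref{ruled}, $\Sigma\subset P(L)\subset P$ for some $(n-2)$-flat
$L$. Write $P(L)=\R^{n-2}\times D$. If $\dim D\leq1$, then $\Sigma$ is a
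hyperflat through $q$, which is excluded. So $D$ is a surface, and $\Sigma$
is a component of $\partial P(L)$ by invariance of domain.

Suppose that $P\cap W\not\subset P(L)$. Then the convex set
$P^\circ\cap W^\circ$ has points both inside and outside of $P(L)$, so it
contains a point $q'\in\partial P(L)$. Since $q'\notin\Sigma$, the segment
$\overline{qq'}\subset W^\circ$ projects to a segment of $D$ that joins two
distinct boundary curves. These are noncompact, as $D$ is contractible. So
the segment cuts $D$ into two unbounded parts. Joining points that diverge in
the two parts and passing to a limit, we obtain a line of $D$ meeting the
segment. The corresponding hyperflat meets $\overline{qq'}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{split}]
Observe first that a nullity geodesic made of nonflat points of $W^\circ$
cannot reach $\partial W$. Indeed, its endpoint would be nonflat by
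\eqref{endpoint}, and so by \eqref{flathyp} the geodesic would be tangent to a
boundary hyperflat, and hence contained in it.

Suppose that there is a point $x\in V_3\cap W^\circ$, and let $F\subset W$ be
its nullity leaf. Then $x\in P(F)^\circ$. The second alternative in
Lemma~\ref{alt} would give conullity at most two at $x$. So
$W\subset P(F)$, and $W$ splits off $F$.

We can thus assume that the conullity is two on the set $V$ of nonflat points
of $W^\circ$. This set is nonempty, since a flat chamber has hyperflats in
its interior. By \eqref{endpoint} and the first observation its leaves are
complete, and Proposition~\ref{parallel} applies to its image in $M$. Fix a
leaf $L\subset V$ and set $P=P(L)=\R^{n-2}\times D$, so that
$L\subset P^\circ$. From now on ``vertical'' refers to this splitting. A small
tubular neighborhood of $L$ lies in $V$. So the elements $g_j$ provided by
Lemma~\ref{rec}, for small $\delta$, preserve both $P$ and $W$.

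Assume that $W$ does not split off $\R^{n-3}$. For an $(n-3)$-flat
$F\subset L$, Lemma~\ref{alt} then gives $P(F)\cap W\subset P(L')$ for some
$(n-2)$-flat $L'$. The points of $L$ are nonflat and interior to $P(L')$, so
$L'$ is parallel to $L$. Therefore
\begin{equation}\label{star}
P(F)\cap W\subset P\quad\text{for every $(n-3)$-flat }F\subset L.
\end{equation}
Moreover $W\not\subset P$. We will reach a contradiction by producing a
hyperflat through a point of $\partial P\cap W^\circ$. Denote by $L_q$ the
vertical flat through $q\in P$.

\medskip

{\it Step 1. There are $q\in\partial P\cap W^\circ$ and points
$p_j\in V\setminus P$ converging to $q$.}

Take any $q_0\in\partial P\cap W^\circ$, and note that $L_{q_0}\subset W$.
Suppose that $R=0$ at all points outside $P$ in some $\delta$-neighborhood of
$L_{q_0}$. Since $L_{q_0}$ is tangent to the nullity, each normal vector $u$
at $q_0$ with $|u|<\delta$ extends to a parallel field along $L_{q_0}$. For
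$z\in L_{q_0}$, the geodesic $\exp_z(tu)$, $0\leq t\leq1$, lies in $P$ for an
initial interval and consists of flat points afterwards. So the parallel
translate of $T_zL_{q_0}$ along it stays in the nullity, and consists of
Jacobi fields. Hence $z\mapsto\exp_z(u)$ is an isometric immersion of
$L_{q_0}$. It preserves distances, since the projection to $L_{q_0}$ is a
1-Lipschitz left inverse. Its image is thus a flat parallel to $L$, and
$q_0\in P^\circ$, which is false.

So there are nonflat points $p_j\notin P$ with $d(p_j,L_{q_0})\to0$. By
Lemma~\ref{rec} we can assume that $g_jp_j\to q$. Then
$q\in\partial P\cap W$, and the vertical flats $g_jL_{q_0}$ converge to $L_q$
in Hausdorff distance. If $q\in\partial W$, the flat $L_q\subset W$ would be
contained in $\partial W$, and then
$d(q_0,\partial W)=d(g_jq_0,\partial W)\to0$. Hence $q\in W^\circ$, and the
points $g_jp_j$ are as required.

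\medskip

Let $L_j\subset V$ be the leaf through $p_j$. It is disjoint from $P$, because
the nullity at a nonflat point of $P$ is vertical. We can assume that $L_j$
converges to a flat $L_\infty\subset W$ through $q$, which is disjoint from
$P^\circ$. Let $y\in D$ be the projection of $q$.

\medskip

{\it Step 2. We have $L_\infty=L_q$.}

The spaces $T_qL_\infty$ and $T_qL_q$ do not span $T_q\tM$. Otherwise some
vector tangent to $L_\infty$ would have a horizontal part pointing to an
interior point of $D$, and $L_\infty$ would meet $P^\circ$. So, if
$L_\infty\neq L_q$, their intersection is an $(n-3)$-flat, and
$L_\infty\subset P$ by \eqref{star}. Then $L_\infty$ projects onto a line of
$D$ through $y$, and there is a hyperflat through $q$, which is excluded.

\medskip

Fix $\rho>0$. The function $d(\cdot,L_q)$ is unbounded on $L_j$, since $L_j$
is not parallel to $L$. Let $B_j\subset L_j$ be the largest closed ball
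centered at $p_j$ on which it is at most $\rho$. By Step 2, the radius of
$B_j$ tends to infinity.

\medskip

{\it Step 3. The maximum of $d(\cdot,P)$ on $B_j$ tends to zero.}

Otherwise, along a subsequence, there are $z_j\in B_j$ with
$d(z_j,P)\geq\e>0$. By Lemma~\ref{rec} we can assume that
$g_jz_j\to z\in W\setminus P$, that $g_jL_j$ converges to a flat, and that
$g_jL_q$ converges to a vertical flat. The limit of the balls $g_jB_j$
contains a closed half-space of the first flat to which $z$ belongs. In
particular it contains an $(n-3)$-flat through $z$. This flat is at bounded
distance from $L$, and hence parallel to a flat $F\subset L$. So
$z\in P(F)\cap W$, contradicting \eqref{star}.

\medskip

To conclude, choose a diameter of $B_j$ with one endpoint at distance $\rho$
from $L_q$. Join the nearest points in $P$ of its two endpoints by a segment.
By Step 3 and the convexity of the distance, the midpoints of these segments
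converge to $q$. So their projections to $D$ subconverge to a geodesic of
length $2\rho$ with midpoint $y$. Letting $\rho\to\infty$, we obtain a line of
$D$ through $y$, and hence a hyperflat through $q\in W^\circ$. This
contradiction proves the theorem.
\end{proof}

Each chamber of a CN3 manifold thus has a canonical splitting
$W=\R^k\times Y$, where $k\geq n-3$ and $Y$ does not split off a line. It is
preserved by the stabilizer $G_W$ of $W$, which acts cocompactly. As for
closed manifolds in \cite{eb}, the Euclidean factor closes up.

\begin{prop}\label{closed}
The group $G_W$ contains a normal subgroup that acts trivially on $Y$ and as
a lattice of translations on $\R^k$. Hence $W/G_W$ is Seifert fibered by
closed flat totally geodesic $k$-manifolds.
\end{prop}
\begin{proof}
If $W$ is a slab this is Bieberbach's theorem, so assume that it is not. Let
$H$ be the identity component of the closure of $\R^kG_W$ in the Lie group
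$\Iso(W)$, where $\R^k$ is the normal subgroup of translations. As $G_W$ is
discrete, $H$ is solvable by Auslander's theorem \cite[Theorem 8.24]{ra}. The
group $G_W\cap H$ is normal in $G_W$ and cocompact in $H$. By the solvable
subgroup theorem \cite[II.7.8]{bh}, it has a characteristic free abelian
subgroup $A$ of finite index. By the flat torus theorem \cite[II.7.1]{bh}, a
subgroup of finite index in $G_W$ centralizes $A$. So the convex displacement
function of each $a\in A$ is bounded on $W$.

If $\partial W=\emptyset$, this function is constant. Otherwise $a$ preserves
each boundary hyperflat, since no two of them are parallel, and its
displacement is constant, hence minimal, there. Each point of $W$ lies on a
geodesic that starts on $\partial W$ and either ends on $\partial W$ or is a
ray in $W$. So the displacement is again constant. Therefore
$A\subset\R^k$, and $A$ is a lattice in $\R^k$ as it is cocompact in $H$.
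\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
Since $\Gamma=\ker S$, conditions $(a)$, $(e)$ and $(f)$ are equivalent by
Theorem~\ref{mB}. The implication $(c)\Rightarrow(b)$ is due to Gromov
\cite{g2}, $(b)\Rightarrow(a)$ follows from $\chi(M)\leq11\|M\|$ in
\cite{kw}, and $(c)\Rightarrow(d)\Rightarrow(a)$ is due to Cheeger and Gromov
\cite{cg}. It remains to see that $(f)$ implies $(c)$, for which we use the
usual collapse of a graph manifold; cf.\ \cite{g2,cg}.

In each chamber $W=\R^k\times Y$, change the metric of $Y$, invariantly under
$G_W$, so that it is a product near the boundary. Then multiply lengths in
$\R^k$ by $\e$. The curvature of the pieces does not depend on $\e$, and their
volume is $O(\e)$. The two sides of a cutting hyperflat now induce on it two
constant inner products, each with volume density at most $\e$. Join them by
the unit speed geodesic $g_s$ in the symmetric space of inner products. It has
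length $O(|\log\e|)$, and the density stays at most $\e$ along it because its
logarithm is affine. Insert between the two sides a collar with metric
$dt^2+g_{s(t)}$, where $s(t)$ is constant near the ends, symmetric about the
middle, and has bounded first and second derivatives. This construction is
$G$-equivariant, also over one-sided hypersurfaces. It gives metrics on $M$
with uniformly bounded curvature and volume $O(\e|\log\e|)$.
\end{proof}

\begin{thebibliography}{CCR2}

\bibitem[BH]{bh} M. Bridson and A. Haefliger,
{\it Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[CCR1]{ccr1} J. Cao, J. Cheeger and X. Rong,
{\it Splittings and Cr-structures for manifolds with nonpositive sectional
curvature}. Invent. Math. {\bf 144} (2001), 139--167.

\bibitem[CCR2]{ccr2} J. Cao, J. Cheeger and X. Rong,
{\it Local splitting structures on nonpositively curved manifolds and
semirigidity in dimension 3}. Comm. Anal. Geom. {\bf 12} (2004), 389--415.

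\bibitem[CG]{cg} J. Cheeger and M. Gromov,
{\it Collapsing Riemannian manifolds while keeping their curvature bounded,
I and II}. J. Differ. Geom. {\bf 23} (1986), 309--346, and {\bf 32} (1990),
269--298.

\bibitem[Ch]{ch} S. S. Chern,
{\it On curvature and characteristic classes of a Riemann manifold}.
Abh. Math. Sem. Univ. Hamburg {\bf 20} (1955), 117--126.

\bibitem[CRW]{crw} C. Connell, Y. Ruan and S. Wang,
{\it Nonpositively curved 4-manifolds with zero Euler characteristic}.
arXiv:2309.15766.

\bibitem[CW]{cw} C. Connell and S. Wang,
{\it Some remarks on the simplicial volume of nonpositively curved
manifolds}. Math. Ann. {\bf 377} (2020), 969--987.

\bibitem[Eb]{eb} P. Eberlein,
{\it Euclidean de Rham factor of a lattice of nonpositive curvature}.
J. Differ. Geom. {\bf 18} (1983), 209--220.

\bibitem[FZ]{fz} L. Florit and W. Ziller,
{\it Manifolds with conullity at most two as graph manifolds}.
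arXiv:1611.06572.

\bibitem[Gh]{gh} M. Ghomi,
{\it Convexity and rigidity of hypersurfaces in Cartan-Hadamard manifolds}.
arXiv:2308.15454.

\bibitem[Gr1]{g1} M. Gromov,
{\it Manifolds of negative curvature}.
J. Differ. Geom. {\bf 13} (1978), 223--230.

\bibitem[Gr2]{g2} M. Gromov,
{\it Volume and bounded cohomology}.
Publ. Math. IH\'ES {\bf 56} (1982), 5--99.

\bibitem[Gu]{gu} F. F. Guimar\~aes,
{\it The integral of the scalar curvature of complete manifolds without
conjugate points}. J. Differ. Geom. {\bf 36} (1992), 651--662.

\bibitem[GZ]{gz} D. Guler and F. Zheng,
{\it Nonpositively curved compact Riemannian manifolds with degenerate Ricci
tensor}. Trans. Amer. Math. Soc. {\bf 363} (2011).

\bibitem[vH]{vh} J. van Heijenoort,
{\it On locally convex manifolds}.
Comm. Pure Appl. Math. {\bf 5} (1952), 223--242.

\bibitem[JN]{jn} L. Jonker and R. Norman,
{\it Locally convex hypersurfaces}.
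Canad. J. Math. {\bf 25} (1973), 531--538.

\bibitem[KW]{kw} I. Kim and X. Wan,
{\it Positivity of simplicial volume for closed nonpositively curved
four-manifolds with nonzero Euler characteristic}. arXiv:2506.09524.

\bibitem[LaS]{las} U. Lang and V. Schroeder,
{\it Kirszbraun's theorem and metric spaces of bounded curvature}.
Geom. Funct. Anal. {\bf 7} (1997), 535--560.

\bibitem[LeS]{ls} B. Leeb and P. Scott,
{\it A geometric characteristic splitting in all dimensions}.
Comment. Math. Helv. {\bf 75} (2000), 201--215.

\bibitem[Ra]{ra} M. S. Raghunathan,
{\it Discrete subgroups of Lie groups}. Springer, 1972.

\bibitem[Re]{re} R. Reilly,
{\it Variational properties of functions of the mean curvatures for
hypersurfaces in space forms}. J. Differ. Geom. {\bf 8} (1973), 465--477.

\bibitem[Sc1]{sc1} V. Schroeder,
{\it Rigidity of nonpositively curved graphmanifolds}.
Math. Ann. {\bf 274} (1986), 19--26.

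\bibitem[Sc2]{sc2} V. Schroeder,
{\it Codimension one tori in manifolds of nonpositive curvature}.
Geom. Dedicata {\bf 33} (1990), 251--263.

\end{thebibliography}
\end{document}
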